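\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\bdd}{\partial}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Fix}{\mathrm{Fix}}

\title{Generic twisting makes a Heegaard splitting unique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose $P$ is a Heegaard surface of genus $g\geq 2$ in a closed orientable $3$--manifold. We alter the gluing map by Dehn twists along a list of curves that depends only on $g$. For almost all choices of exponents, every Heegaard surface of the resulting manifold, whatever its genus, is isotopic to $P$ or to a stabilization of $P$.

In particular, for each $g\geq 2$ there are closed hyperbolic $3$--manifolds with exactly one Heegaard surface of each genus $h\geq g$ and none of lower genus. This removes the bound on the genus from the uniqueness examples of Scharlemann and Tomova.
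\end{abstract}

\maketitle

\section{Introduction}

Suppose $P$ is a Heegaard surface for a closed orientable $3$--manifold $M$. Call $P$ {\em solitary} if every Heegaard surface for $M$ is isotopic, as an unoriented surface, to $P$ or to a stabilization of $P$. The standard splittings of $S^3$ and of lens spaces are solitary, by theorems of Waldhausen \cite{Wa1} and Bonahon--Otal \cite{BoO}.

Can a closed hyperbolic manifold behave in the same way? Scharlemann and Tomova \cite{ST} proved that a Heegaard surface $Q$ is isotopic to $P$ or to a stabilization of $P$ whenever $2\,\mathrm{genus}(Q)$ is less than the Hempel distance $d(P)$. So for each $g\geq 2$ and each $h$ there is a manifold whose genus $g$ splitting has no competitor of genus at most $h$. The manifold depends on $h$, and distance alone cannot do better: Johnson \cite{Jo} has found manifolds with a splitting of high distance and a second unstabilized splitting. The Dehn filling theorems of Moriah--Rubinstein \cite{MR} and Rieck--Sedgwick \cite{RiS} also begin by bounding the genus.

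Nor is it enough for $M$ to be non-Haken, as Sedgwick's Seifert fibered examples show \cite{Se}. A non-Haken manifold has finitely many unstabilized splittings (Li \cite{Li1}), and in the hyperbolic case an algorithm lists them (Colding--Gabai--Ketover \cite{CGK}), but these results do not predict the list. We know of no closed hyperbolic manifold that has been shown to have a solitary splitting. We will show that, in a natural sense, most do.

Fix a genus $g$ handlebody with boundary $P$ and let $\D$ be its set of meridian curves. For a mapping class $w$ of $P$, let $M(w)$ be the manifold with Heegaard surface $P$ whose two handlebodies have meridian sets $\D$ and $w(\D)$. A {\em twist word} is an expression
$$w(k)=u_0\,T_{c_1}^{k_1}\,u_1\,T_{c_2}^{k_2}\cdots T_{c_m}^{k_m}\,u_m .$$
Here the $u_i$ are fixed mapping classes, the $T_{c_i}$ are Dehn twists about fixed curves, and $k=(k_1,\ldots,k_m)\in\Z^m$ varies. Given pants decompositions $\alpha$ and $\beta$ of $P$, an {\em $(\alpha,\beta)$--block} is a run of $6g-6$ consecutive twists, first about the curves of $\alpha$ and then about those of $\beta$, with trivial $u_i$ between them.

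A subset of $\Z^m$ is {\em sparse} if it is a finite union of sets, none of which contains two vectors $k,k'$ with $k'_i-k_i\geq 5$ for all $i$. A sparse set meets each line parallel to $(1,\ldots,1)$ in a bounded number of points. It therefore occupies a fraction $O(1/R)$ of the cube $[-R,R]^m$.

\medskip
\noindent{\bf Theorem \ref{thm:main}}\quad{\sl For each $g\geq 2$ there are pants decompositions $\alpha,\beta$ of $P$ with the following property. If a twist word contains five disjoint $(\alpha,\beta)$--blocks then, for all $k$ outside a sparse set, $M(w(k))$ is irreducible and non-Haken and $P$ is solitary.}

\medskip
This can be read as a statement about probability. Fix a finite set of curves containing $\alpha\cup\beta$, draw $m$ curves from it at random, and twist about them with random exponents in $[-R,R]$. As $R\to\infty$ and then $m\to\infty$, the probability that the splitting is solitary tends to $1$. We make no claim about the opposite order of limits.

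Taking all the exponents equal gives:

\medskip
\noindent{\bf Corollary \ref{cor:main}}\quad{\sl For any $g\geq 2$ and any $d$ there is a closed hyperbolic $3$--manifold $M$ so that
\begin{itemize}
\item $M$ has a genus $g$ Heegaard surface $P$ with $d(P)\geq d$, and
\item up to isotopy $M$ has exactly one Heegaard surface of each genus $h\geq g$, and none of genus less than $g$.
\end{itemize}}

\medskip
The twisting curves form a link $L$ whose exterior does not depend on $k$. The central step is a Dehn filling theorem with no hypothesis on genus (Theorem \ref{thm:stack}): for generic $k$, any Heegaard surface can be swept across $L$ meeting it in at most two points at a time. The pair $\alpha,\beta$ is chosen so that an incompressible surface in the complement of $L$ cannot pass through a block. Together these facts force a strongly irreducible sweep-out to be parallel to $P$ at some moment.

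Several of the tools are due to others. The identity in Section \ref{sec:weights} is a form of Hatcher's argument for boundary slopes \cite{Ha}, which Jaco and Sedgwick \cite{JS} extended to normal and almost normal surfaces. Section \ref{sec:sweep} adapts the thin position arguments of Gabai \cite{Ga} and Thompson \cite{Th}; compare Rubinstein \cite{Ru} and Stocking \cite{St}. The closest precedent for Theorem \ref{thm:stack} is the work of Bachman, Derby-Talbot and Sedgwick \cite{BDS1,BDS2}, who use almost normal surfaces with boundary to control splittings of every genus under gluing along tori. The labelling in Lemma \ref{lem:bicomp} follows Rubinstein--Scharlemann \cite{RS}. Non-Haken manifolds of large distance were first constructed by Li \cite{Li2}.

\section{Preliminaries}

All $3$--manifolds are compact and orientable, and all surfaces in them are two-sided. A Heegaard surface is {\em strongly irreducible} if it has compressing disks on both sides and each one on one side meets each one on the other. We use two consequences of the work of Casson and Gordon; the first also uses \cite{Wa1}.

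\begin{thm}\label{thm:CG}{\rm\cite{CG}}
\begin{enumerate}
\item If $M\neq S^3$ is closed, irreducible and non-Haken, then every unstabilized Heegaard surface for $M$ is strongly irreducible.
\item A $3$--manifold with a strongly irreducible Heegaard splitting has incompressible boundary.
\end{enumerate}
\end{thm}

Write $M(w)=A\cup(P\times I)\cup B$, with $A$ the lower and $B$ the upper handlebody, and call the surfaces $P\times\{t\}$ {\em levels}. Given a twist word, let $\gamma_i$ be the image of $c_i$ under the part of $w(k)$ that precedes $T_{c_i}^{k_i}$. Place $\gamma_1,\ldots,\gamma_m$ on successive levels. They form the {\em twisting link} $L$.

A Dehn twist about a curve in a level can be effected by surgery on that curve. So the exterior $X$ of $L$ is independent of $k$. Its $i$th boundary torus has a basis $\mu_i,\lambda_i$, also independent of $k$, in which $\lambda_i$ is the slope of the level and the meridian of $\gamma_i$ is $\mu_i+k_i\lambda_i$. We choose the handedness of twists so that all these bases are positively oriented on $\bdd X$.

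Trees are simplicial, and groups act on them without inversions. An element or subgroup is {\em elliptic} if it fixes a vertex. We need the following standard facts \cite{Ser}.
\begin{itemize}
\item If $a$, $b$ and $ab$ are elliptic, so is $\langle a,b\rangle$.
\item Finitely many subtrees that meet pairwise have a common vertex.
\item A finitely generated abelian group is either elliptic or acts by translations on an invariant line.
\end{itemize}
A properly embedded surface in a $3$--manifold determines an action of the fundamental group on the tree dual to its preimage in the universal cover. A loop that crosses the surface $n$ times has translation length at most $n$.

\begin{defin}
Pants decompositions $\alpha,\beta$ of $P$ form a {\em blocking pair} if every action of $\pi_1P$ on a tree in which all the curves of $\alpha\cup\beta$ are elliptic has a fixed vertex.
\end{defin}

The two decompositions in a blocking pair have no curve in common, since $\pi_1P$ would split over such a curve. The next lemma explains the name.

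\begin{lemma}\label{lem:block}
Suppose $\alpha,\beta$ is a blocking pair and $F\subset P\times I$ is a properly embedded incompressible surface without sphere components. Suppose each curve of $\bdd F$ is parallel in $P\times\bdd I$ to a curve of $\alpha\times\{0\}$ or $\beta\times\{1\}$. Then $F$ can be isotoped rel boundary off $P\times\{1/2\}$.
\end{lemma}

\begin{proof}
A closed component of $F$ is isotopic to a level \cite{Wa2}. Let $F_0$ be a component with boundary. The curves of $\alpha\cup\beta$ are elliptic in the tree dual to $F_0$, so $\pi_1P$ fixes a vertex. Hence $F_0$ separates, and $\pi_1F_0$ maps isomorphically to the fundamental group of one side. That side is a product \cite[Theorem 10.2]{He1}. So $F_0$ is parallel to a connected subsurface of $P\times\bdd I$, which lies in a single end. Push each such component close to its end.
\end{proof}

We also record a restriction on Heegaard surfaces that miss a level.

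\begin{lemma}\label{lem:side}
Suppose $M=M(w)$ is not $S^3$ and $Q$ is a strongly irreducible Heegaard surface disjoint from a level $P'$. Then $Q$ does not compress in $M-P'$ on the side that contains $P'$.
\end{lemma}

\begin{proof}
Let $V$ be the handlebody bounded by $P'$ that contains $Q$. Let $H$ be the side of $Q$ containing $P'$, and let $H'\subset V$ be the other side. If $Q$ compresses in $H\cap V$, compress it there maximally.

Any sphere that arises bounds a ball in $V$. The ball does not contain $Q$, since a Heegaard surface lies in a ball only in $S^3$. Filling in these balls gives a nontrivial compression body $C\subset H\cap V$ with $\bdd_+C=Q$. Since $C\neq H$, the surface $\bdd_-C$ is nonempty.

Now $Q$ is a strongly irreducible Heegaard surface for $H'\cup C$. By Theorem \ref{thm:CG}, $\bdd_-C$ is incompressible in $H'\cup C$. By maximality it is incompressible in the rest of $V$. But a handlebody contains no closed incompressible surface.
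\end{proof}

\section{Weights on a triangulation and their boundary values}\label{sec:weights}

Throughout this section $X$ is a connected oriented $3$--manifold. Its boundary consists of tori $T_1,\ldots,T_m$, each with a positively oriented basis $\mu_i,\lambda_i$, and possibly some surfaces of higher genus, each with a pants decomposition. Fix a simplicial triangulation of $X$ in which
\begin{itemize}
\item $\bdd X$ is a full subcomplex,
\item the edges in each $T_i$ are straight in a flat structure on $T_i$, and
\item the pants curves have disjoint annular neighborhoods that are subcomplexes without interior vertices.
\end{itemize}

\begin{defin}
A {\em weight} is a function $x$ from the edges to the nonnegative integers satisfying three conditions.
\begin{enumerate}
\item[(W1)] In each tetrahedron, add the values of $x$ over each of the three pairs of opposite edges. Two of the three sums are equal.
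\item[(W2)] On $T_i$ we have $x=|\varphi_i|$ for an integral $1$--cocycle $\varphi_i$. Its sign is chosen so that $n_i=\varphi_i(\lambda_i)\geq0$.
\item[(W3)] On the rest of $\bdd X$, $x$ is constant on the edges that cross any one annulus and zero on all other edges.
\end{enumerate}
A vector $k\in\Z^m$ is {\em special} for $X$ if there is a weight with some $n_i\neq0$ and with $|\varphi_i(\mu_i+k_i\lambda_i)|\leq2$ for all $i$.
\end{defin}

\begin{prop}\label{prop:sparse}
The special vectors form a sparse set.
\end{prop}

\begin{proof}
A {\em type} for a weight consists of a choice of two equal sums in each tetrahedron, a sign $\sigma(e)$ for each oriented edge of each $T_i$ with $x(e)=\sigma(e)\varphi_i(e)$, and the set of $i$ with $n_i\neq0$. There are finitely many types. It suffices to show that if $k$ and $k'$ are special by way of weights $x,x'$ of the same type, then $k'_i-k_i<5$ for some $i$.

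For an oriented triangle $\Delta$ with edges $e_1,e_2,e_3$ in cyclic order, put
$$\omega(\Delta)=\sum_{j\in\Z/3}\big(x(e_j)x'(e_{j+1})-x(e_{j+1})x'(e_j)\big).$$
This changes sign with the orientation of $\Delta$.

Consider a tetrahedron, with sums $a,b,c$ for $x$ and $a',b',c'$ for $x'$. Each of its faces contains one edge from each opposite pair, always in the same cyclic order. Two edges from different pairs lie in exactly one common face. So the total of $\omega$ over the four faces is
$$(ab'-ba')+(bc'-cb')+(ca'-ac').$$
This vanishes, because the same two sums are equal for $x$ and for $x'$. Adding over all tetrahedra, the total of $\omega$ over $\bdd X$ is zero.

On a triangle in a boundary component of higher genus, $x$ and $x'$ are linearly dependent by (W3), so $\omega=0$.

On a triangle in $T_i$, orient the edges cyclically. By the cocycle condition, the number
$$\delta=\varphi_i(e_j)\varphi'_i(e_{j+1})-\varphi_i(e_{j+1})\varphi'_i(e_j)$$
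does not depend on $j$, and $\omega=\delta\sum_j\sigma(e_j)\sigma(e_{j+1})$. If the three signs are not all equal, the last sum is $-1$. If they are all equal, both cocycles vanish on the triangle. Either way $\omega=-\delta$. Now $\delta$ is twice the integral over the triangle of the wedge product of the piecewise constant $1$--forms determined by $\varphi_i$ and $\varphi'_i$. So the total of $\delta$ over $T_i$ is
$$2\big(\varphi_i(\mu_i)\varphi'_i(\lambda_i)-\varphi_i(\lambda_i)\varphi'_i(\mu_i)\big).$$

Write $\varphi_i(\mu_i)=-k_in_i+\epsilon_i$ with $|\epsilon_i|\leq2$, and similarly for $\varphi'_i$. We have shown that
$$\sum_i\big((k'_i-k_i)n_in'_i+\epsilon_in'_i-\epsilon'_in_i\big)=0.$$
The terms with $n_i=n'_i=0$ vanish. In each of the others, and there is at least one, $n_i$ and $n'_i$ are positive integers. Such a term is positive if $k'_i-k_i\geq5$.
\end{proof}

\begin{lemma}\label{lem:tree}
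Suppose $\pi_1X$ acts on a tree so that the pants curves are elliptic, each $\mu_i+k_i\lambda_i$ has translation length at most $2$, and some $\lambda_i$ is not elliptic. Then $k$ is special.
\end{lemma}

\begin{proof}
Map the vertices of the universal cover of $X$ equivariantly to vertices of the tree, as follows. The stabilizer of a lifted pair of pants is elliptic; send all of its vertices to one fixed vertex. Do the same for a lifted torus whose stabilizer is elliptic. Send the vertices of any other lifted torus into the line along which its stabilizer translates. Interior vertices are unconstrained.

Let $x(e)$ be the distance between the images of the ends of a lift of $e$. Then (W1) is the four point condition for a tree, and (W3) holds by construction. For (W2), let $\varphi_i$ be signed displacement along the line, or zero in the elliptic case. The translation length of a loop $\gamma$ in $T_i$ is then $|\varphi_i(\gamma)|$.
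\end{proof}

The next lemma concerns only surfaces, and is proved in the appendix.

\begin{lemma}\label{lem:list}
There is a list $c_1,\ldots,c_m$ of curves in $P$ with the following property. For any integers $k_i$, an action of $\pi_1P$ on a tree has a fixed vertex provided all the curves $\gamma_i=T_{c_1}^{k_1}\cdots T_{c_{i-1}}^{k_{i-1}}(c_i)$ are elliptic.
\end{lemma}

\begin{cor}\label{cor:pair}
Blocking pairs exist in every genus $g\geq2$.
\end{cor}

\begin{proof}
Let $\alpha$ be any pants decomposition. With the list of Lemma \ref{lem:list}, put $\beta=T_{c_1}^r\cdots T_{c_m}^r(\alpha)$. Let $X$ be $P\times I$ with $c_1,\ldots,c_m$ drilled out at successive levels and with $\alpha$ drawn on both ends. By Proposition \ref{prop:sparse} we can choose $r$ so that $(r,\ldots,r)$ is not special for $X$.

Filling the slopes $\mu_i+r\lambda_i$ gives $P\times I$ again, now with $\alpha$ on the bottom, $\beta$ on the top, and cores $\gamma_i$. Take an action of $\pi_1P$ in which $\alpha\cup\beta$ is elliptic and pull it back to $\pi_1X$. By Lemma \ref{lem:tree} every $\gamma_i$ is elliptic. By Lemma \ref{lem:list} there is a fixed vertex.
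\end{proof}

\section{How a sweep-out crosses the link}\label{sec:sweep}

Throughout this section $\bdd X$ consists of tori and $k$ is not special for $X$. Let $M$ be obtained by filling the slopes $\mu_i+k_i\lambda_i$, and let $L$ be the link of cores. We take the meridians of $L$ to be straight in the flat structures on the $T_i$.

A fixed edge loop representing $\mu_i$ winds $|k_i|$ times around the $i$th solid torus. We assume every $|k_i|$ is so large that some edge of $T_i$ winds around more than twice. Any annulus in $T_i$ bounded by two meridians is then crossed by a segment of that edge.

Let $Q$ be any Heegaard surface for $M$, possibly a sphere. Choose a sweep-out $h\colon M\to[0,1]$ whose extreme level sets are spines of the two handlebodies and whose other level sets $Q_s$ are isotopic to $Q$. When $L$ is in general position, the critical values of $h|L$ cut $[0,1]$ into intervals. The {\em width} is the sum of $|Q_s\cap L|$, with one $s$ taken from each interval. A position of least width is {\em thin}. Call an interval {\em wide} if it begins at a minimum of $L$, ends at a maximum, and has $|Q_s\cap L|>2$. Our aim is to show that a thin position has no wide interval.

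An {\em upper disk} for $Q_s$ is an embedded disk whose boundary consists of an arc in $Q_s$, its {\em base}, and an arc of $L$ with interior above $Q_s$. The disk lies above $Q_s$ near its boundary and is otherwise disjoint from $L$, but its interior may cross $Q_s$ in circles. We use the same name for the part of the disk that lies in $X$. {\em Lower disks} are defined symmetrically. An upper and a lower disk for $Q_s$ are {\em opposed} if they are disjoint, except possibly for common ends of their bases.

Sliding an arc of $L$ across an upper disk, to an arc with one maximum just above the base, does not increase the width. Moving a maximum below a minimum, or cancelling the two, decreases it. So in a thin position the arcs of two opposed disks must together form a whole component of $L$ \cite[Section 4]{Ga}.

\begin{lemma}\label{lem:opposed}
If $L$ is in thin position and $s$ lies in a wide interval, then $Q_s$ has no opposed disks.
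\end{lemma}

\begin{proof}
Otherwise slide the component $K$ formed by the two arcs across the disks, so that it lies in $Q_s$. Tilting $K$ slightly gives a thin position. Since the interval is wide, some other component $K'$ meets $Q_s$. There is no upper disk for $K'$ disjoint from $K$, since we could use it to move a maximum below the minimum of $K$. Likewise there is no such lower disk.

The surface $F=Q_s\cap X$ has two longitudinal boundary curves at $K$, and its other boundary curves are meridians. Compress $F$ in $X$ as far as possible to obtain $F'$, and consider the tree dual to $F'$. Every meridian of $L$ has translation length at most $2$. By Lemma \ref{lem:tree} the longitude of $K'$ is elliptic, so its path in the tree backtracks.

Hence an arc spanning the annulus between two consecutive curves of $\bdd F'$ at $K'$ is homotopic rel endpoints into $F'$. Since $F'$ is incompressible, the loop theorem gives a $\bdd$--compressing disk for $F'$ across that annulus. Move its base off the disks added in the compressions, and undo the compressions. The result is an upper or lower disk for $K'$ that is disjoint from $K$, a contradiction.
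\end{proof}

We now bring in the triangulation, which is carried along whenever $L$ is isotoped. An upper or lower disk for $L$ is {\em clean} if it meets $\bdd X$ in a segment of an edge and is otherwise disjoint from the $1$--skeleton. An upper or lower {\em edge disk} is defined as above, with an arc inside an interior edge of $X$ in place of the arc of $L$. It is required to lie in the interior of $X$ and to miss the rest of the $1$--skeleton.

\begin{defin}
A {\em configuration} is a position of $L$ and the triangulation, with $L$ thin, together with a subinterval $[a,b]$ of a wide interval, so that
\begin{itemize}
\item for $s\in[a,b]$, $Q_s$ contains no vertex and meets the filling solid tori in meridian disks with straight boundaries;
\item $h$ is Morse on the interior edges, with distinct critical values, none equal to $a$ or $b$;
\item $Q_a$ has a clean lower disk lying in $h\leq a$, and $Q_b$ has a clean upper disk lying in $h\geq b$.
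\end{itemize}
The critical values on interior edges cut $[a,b]$ into subintervals. For each, count the points in which $Q_s$ meets the interior edges. The {\em complexity} is the list of these counts in non-increasing order. Complexities are well ordered lexicographically.
\end{defin}

Any wide interval of a thin position gives a configuration. Take $a$ and $b$ near its ends, so that there are small lower and upper disks at the minimum and the maximum. Move the vertices out of $h^{-1}[a,b]$, sliding those on $\bdd X$ along $L$. Rotate the meridians so that each of the two small disks meets $\bdd X$ in a segment of an edge. Finally, push the interior edges off the two disks across their bases.

\begin{lemma}\label{lem:minimal}
In a configuration of least complexity, let $s\in(a,b)$ be a regular value for the interior edges. Then neither of the following occurs.
\begin{enumerate}
\item An arc inside an interior edge has its ends on $Q_s$, crosses $Q_s$ in between, and can be slid into $Q_s$ rel endpoints in the complement of $\bdd X$ and the rest of the $1$--skeleton.
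\item $Q_s$ has opposed disks, each of which is either clean or an edge disk.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n$ be the count at $s$.

In situation (1), replace the arc by a nearly horizontal arc with at most one critical point. This deletes parts of the edge both above and below $Q_s$. The subinterval containing $s$ is replaced by subintervals with counts at most $n-2$. No other subinterval is subdivided, and no count increases. The clean disks at $a$ and $b$ are not disturbed, since the only new arc lies close to $Q_s$. So the complexity drops.

In situation (2), the disks cannot both be disks for $L$, by Lemma \ref{lem:opposed}.

\medskip
{\bf Case 1}\quad Both are edge disks.

If their arcs have a common end, we are in situation (1). Otherwise slide the upper arc to just below $Q_s$ and the lower arc to just above it. The count $n$ is replaced by $n-2,\,n-4,\,n-2$, and the complexity drops as before.

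\medskip
{\bf Case 2}\quad One is a clean disk $D$ and the other is an edge disk $E$.

Say $D$ is the lower disk. Slide the arc of $E$ to just below $Q_s$. The disk $D$ crosses an annulus of $\bdd X$ that lies below $Q_s$. If this annulus contains vertices, slide them close to one of its ends by an isotopy that preserves $D$ and takes meridians to meridians. The edges attached to them trail alongside the annulus, below $Q_s$ and away from $D$.

Now slide the rest of this arc of $L$ across $D$, leaving the trailing edges behind, until it lies just below the base. The new position of $L$ is thin, and $[s,b]$ lies in a wide interval. What remains of $D$ is a clean lower disk in $h\leq s$. Above $Q_s$ we have only deleted an arc of an edge, so the clean disk at $b$ survives. We have a configuration on $[s,b]$ in which the count at $s$ is $n-2$ and no other count has increased. Its complexity is smaller.
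\end{proof}

\begin{lemma}\label{lem:normal}
In a configuration of least complexity, the $2$--skeleton can be isotoped rel $\bdd X$ and the $1$--skeleton so that, for some $s\in(a,b)$, $Q_s$ is transverse to the triangulation and every arc in which it meets a triangle joins two different sides.
\end{lemma}

\begin{proof}
The boundary triangles have this property already, by straightness. Since $\bdd X$ is full, each boundary edge lies in an interior triangle. Isotope such triangles to contain the two clean disks, and put the triangles in general position with respect to $h$.

An outermost arc of $Q_s$ with both ends on one side of a triangle cuts off an upper or lower disk. It is a clean disk if that side lies in $\bdd X$, and an edge disk otherwise. Label a regular value $s$ {\em high} or {\em low} if there is an upper or a lower disk of this kind. Values near $a$ are low and values near $b$ are high. By Lemma \ref{lem:minimal} no value has both labels. We need an unlabelled value. If there is none, then some critical value has low values just below it and high values just above it.

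Suppose the critical point is a minimum of an interior edge. Just above it there is a small lower edge disk, which can be chosen to miss the interiors of the triangles. It is opposed to the upper disk, contrary to Lemma \ref{lem:minimal}. A maximum is excluded in the same way.

So the critical point lies in the interior of a triangle. Neither label persists across it. It is therefore a saddle whose four prongs run to the boundary of the triangle, and the lower and upper disks converge to two adjacent sectors. These sectors meet only along a prong. Push them off the triangle to opposite sides, keeping their bases in the critical level surface. They become opposed disks for that surface, again contrary to Lemma \ref{lem:minimal}.
\end{proof}

\begin{thm}\label{thm:stack}
Suppose $X$ is a connected $3$--manifold whose boundary consists of tori. For all $k$ outside a sparse set, the following holds for every Heegaard surface $Q$ of the filled manifold. The link $L$ of cores can be isotoped in a sweep-out by $Q$ so that each component has one minimum and one maximum, and different components occupy disjoint intervals of height.
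\end{thm}

\begin{proof}
We have excluded the special vectors and those with a small entry, and these form a sparse set. Put $L$ in thin position. If there is no wide interval, every $Q_s$ meets $L$ in at most two points and we are done.

Otherwise take a configuration of least complexity and the surface $Q_s$ of Lemma \ref{lem:normal}. Put $x(e)=|Q_s\cap e|$. Then (W2) holds, with $\varphi_i$ given by intersection with the coherently oriented meridians $Q_s\cap T_i$. We have $\varphi_i(\mu_i+k_i\lambda_i)=0$ for all $i$, and some $n_i\neq0$. Since $k$ is not special, verifying (W1) will give a contradiction.

Let $\Delta$ be a tetrahedron. Ignoring circles inside faces, $Q_s\cap\bdd\Delta$ is a family of disjoint normal curves. It consists of triangles around the vertices and some number $r$ of parallel copies of one other curve $c$. If $r>0$, then $c$ meets the edges of the three opposite pairs $p$, $q$ and $p+q$ times respectively, for coprime $p,q\geq0$. Since $\bdd X$ is full, one of the two edges met $p+q$ times is an interior edge $e$. We claim that $p+q\leq2$.

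Suppose $p+q\geq3$ and $r=1$. Take three consecutive points of $c$ on $e$. The two segments between them lie on opposite sides of $c$. Each segment, together with the arc of $c$ that joins its ends and avoids the third point, bounds a disk in $\bdd\Delta$. These disks meet only at the middle point. Push them into $\Delta$, fixing the segments and keeping the arcs of $c$ in $Q_s$. They become opposed edge disks, contrary to Lemma \ref{lem:minimal}(2).

Suppose $p+q\geq3$ and $r\geq2$. The copies of $c$ cross $e$ in groups of $r$. Around a gap between two groups are four consecutive points, the inner two on an outermost copy of $c$ and the outer two on the next copy. The segment of $e$ joining the outer points, together with an arc of the second copy, bounds a disk in $\bdd\Delta$. Pushing it into $\Delta$ in the same way contradicts Lemma \ref{lem:minimal}(1). This proves the claim.

A triangle contributes $(1,1,1)$ to the three sums in (W1). By the claim, each copy of $c$ contributes $(0,2,2)$ or $(2,2,4)$, in some fixed order. So two of the sums are equal.
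\end{proof}

\section{Surfaces in the complement of the twisting link}

Fix a blocking pair $\alpha,\beta$ and a twist word with five disjoint $(\alpha,\beta)$--blocks. Let $M=M(w(k))$, let $L$ be the twisting link, and let $X$ be its exterior.

The components of $L$ that come from one block form two pants decompositions $f(\alpha)$ and $f(\beta)$, where $f$ is the part of the word up to the middle of the block. They are again a blocking pair. Put each of the two in a single level. The level halfway between them is the {\em middle level} of the block. Call the second, third and fourth blocks {\em inner}.

Each of the six pants decompositions in the inner blocks determines two further manifolds: the part of $X$ below a level just beneath it, and the part above a level just over it. Draw the pants decomposition on the new boundary component of each. These twelve manifolds do not depend on $k$.

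\medskip
{\sl From now on assume that $k$ is not special for $X$ or for any of these twelve manifolds, and that it satisfies the conclusion of Theorem \ref{thm:stack}. This excludes only a sparse set.}

\begin{lemma}\label{lem:small}
$M$ is irreducible and non-Haken, and no curve of an inner block is a meridian of $A$ or $B$.
\end{lemma}

\begin{proof}
In any action of $\pi_1M$ on a tree, every component of $L$ is elliptic by Lemma \ref{lem:tree}. So the group of a middle level fixes a vertex. That group maps onto $\pi_1M$, so $\pi_1M$ does not split. Hence $M$ contains no closed incompressible surface of positive genus and no nonseparating sphere. Every separating sphere has a simply connected side, which is a ball by Perelman's theorem \cite{MT}.

Suppose a curve of an inner block bounds a disk in the handlebody below its level. The group of that handlebody acts without a fixed vertex on the tree dual to the disk, and the pants decomposition containing the curve is elliptic. Apply Lemma \ref{lem:tree} to the corresponding part of $X$. It shows that all the curves of the first block are elliptic. So the group of the first middle level fixes a vertex. This is impossible, as that group maps onto the group of the handlebody. For $B$, use the fifth block.
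\end{proof}

Let $X'$ be the exterior of the union of one or more inner blocks. The levels containing these curves meet $X'$ in a collection $\mathcal P$ of pairs of pants. They cut $X'$ into two handlebodies and some copies of $P\times I$. We call the copy lying between the two halves of a block a {\em chamber}. No two chambers are adjacent.

By Lemma \ref{lem:small}, $\mathcal P$ is incompressible. It follows that $X'$ is irreducible and that the middle levels of its blocks are incompressible in $X'$.

It also follows that $M\neq S^3$. Otherwise Theorem \ref{thm:stack}, applied to a Heegaard sphere, would give a sphere in $X'$ with components of the link on both sides.

Suppose now that $Q\subset X'$ is a strongly irreducible Heegaard surface for $M$, with sides called $+$ and $-$. Give a chamber $Z$ the label $+$ or $-$ if some curve in $Q\cap Z$ bounds a compressing disk for $Q$ in $X'$ on that side.

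\begin{lemma}\label{lem:unlabelled}
$Q$ can be isotoped in $X'$ off the middle levels of all unlabelled chambers.
\end{lemma}

\begin{proof}
Let $Z$ be an unlabelled chamber. Suppose $D$ is a compressing disk for $Q\cap Z$ in $Z$, or an innermost disk of $\mathcal P\cap\bdd Z$ bounded by a curve of $Q$. Since $Z$ has no label, $\bdd D$ bounds a disk $E\subset Q$. The sphere $D\cup E$ bounds a ball in $X'$, which does not contain $Q$ because $M\neq S^3$.

Isotope $E$ across this ball. This reduces $|Q\cap\mathcal P|$. It creates no label, since any curve of the new surface in a chamber can be moved off the new disk. When no such move remains, $Q$ meets each unlabelled chamber in an incompressible surface whose boundary is essential in $\mathcal P$. Now apply Lemma \ref{lem:block}.
\end{proof}

\begin{lemma}\label{lem:bicomp}
A strongly irreducible Heegaard surface that is disjoint from two inner blocks does not compress on both sides in their exterior.
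\end{lemma}

\begin{proof}
Let $X'$ be that exterior, with chambers $Z_1$ and $Z_2$, and suppose $Q$ compresses on both sides in $X'$. By an isotopy of $X'$ we can shrink either compressing disk into $Z_1$. So there is a generic isotopy of $Q$ in $X'$ that begins with $Z_1$ labelled $-$ and ends with $Z_1$ labelled $+$.

Suppose both chambers are labelled at every regular time. By strong irreducibility they never carry opposite labels. So at each regular time they carry one and the same label. A tangency of $Q$ with $\mathcal P$ is incident to only one chamber, and the label of the other persists through it. Hence the common label never changes, a contradiction.

So at some time a chamber is unlabelled. By Lemma \ref{lem:unlabelled} we can isotope $Q$ off its middle level $P'$. As $P'$ is incompressible in $X'$, the compressing disks on both sides of $Q$ can be taken disjoint from $P'$. This contradicts Lemma \ref{lem:side}.
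\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
Suppose $\alpha,\beta$ is a blocking pair and a twist word contains five disjoint $(\alpha,\beta)$--blocks. Then, for all $k$ outside a sparse set, $M(w(k))$ is irreducible and non-Haken and $P$ is solitary.
\end{thm}

\begin{proof}
The first assertion is Lemma \ref{lem:small}. It remains to show that any unstabilized Heegaard surface $Q$ is isotopic to $P$. By Theorem \ref{thm:CG}, $Q$ is strongly irreducible.

Put $c=6g-6$. Let $L'$ be the union of the three inner blocks, which has $3c$ components, and let $X'$ be its exterior. By Theorem \ref{thm:stack} there are parallel copies $Q_0,\ldots,Q_{3c}$ of $Q$, disjoint from $L'$, with exactly one component of $L'$ between each two consecutive copies. The words above and below will now refer to this ordering.

Let $i$ be the largest index for which $Q_i$ compresses below in $X'$. It exists because $Q_0$ compresses below. By Lemma \ref{lem:bicomp}, $Q_i$ does not compress above. Since $Q_{3c}$ does, there is a least $l>i$ for which $Q_l$ compresses above in $X'$.

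If $l=i+1$, forget the block containing the component between $Q_i$ and $Q_l$. These two surfaces are parallel in the exterior of the other two blocks. So $Q_i$ compresses on both sides there, contrary to Lemma \ref{lem:bicomp}. Hence there are indices $j$ with $i<j<l$, and for each of them $Q_j$ is incompressible in $X'$. By Lemma \ref{lem:unlabelled}, each such $Q_j$ is isotopic in $X'$ to a surface $Q'_j$ that misses all three middle levels.

\medskip
{\bf Claim}\quad Some $Q'_j$ has middle levels on both sides.

\medskip
Suppose not, and call the side of $Q'_j$ containing the middle levels {\em large}. The other side lies in a single component of the complement of the middle levels, so it contains at most $c$ components of $L'$. Thus $j\leq c$ if the large side is above, and $j\geq2c$ if it is below. The indices $j$ are consecutive, so the large side is above for all of them or below for all of them. By symmetry, suppose it is above.

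Choose an inner block that does not contain the component between $Q_{l-1}$ and $Q_l$. In the exterior of this block $Q'_{l-1}$ is isotopic to $Q_l$, so it compresses above. The middle level of the block is incompressible in that exterior, so the disk can be taken to miss it. But this middle level lies above $Q'_{l-1}$. This contradicts Lemma \ref{lem:side} and proves the claim.

\medskip
The surface $Q'_j$ given by the claim lies in the product region of $M$ between two consecutive middle levels, and separates them. By Lemma \ref{lem:side}, applied to each of the two levels, it is incompressible in that product. So it is isotopic to a level \cite{Wa2}, that is, to $P$.
\end{proof}

For $g\geq3$ these manifolds are all hyperbolic. Indeed they have Heegaard genus $g$, and by geometrization \cite{MT} a closed irreducible non-Haken manifold that is not hyperbolic is a small Seifert space, of genus at most $2$. We can also arrange for large distance.

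\begin{cor}\label{cor:main}
For any $g\geq2$ and any $d$ there is a closed hyperbolic $3$--manifold $M$ with a genus $g$ Heegaard surface $P$ of distance at least $d$ so that, up to isotopy, $M$ has exactly one Heegaard surface of each genus $h\geq g$ and none of genus less than $g$.
\end{cor}

\begin{proof}
We may assume $d$ is large. Following Hempel \cite{He2}, choose $u$ and $v$ so that the meridian sets $\D^-=u^{-1}(\D)$ and $\D^+=v(\D)$ are at distance more than $d$ from $\alpha\cup\beta$ in the curve complex. Let $T_\alpha$ and $T_\beta$ be the products of the twists about the curves of $\alpha$ and of $\beta$, and put
$$M=M\big(u\,(T_\alpha^rT_\beta^r)^5\,v\big).$$
For large $r$, $P$ is solitary by Theorem \ref{thm:main}. Since stabilization is unique, this gives the count of Heegaard surfaces.

The distance estimate is standard. Meridian sets are quasiconvex \cite{MM2}, so by the bounded geodesic image theorem \cite{MM1} the curves of $\D^\pm$ have bounded twisting about each curve of $\alpha\cup\beta$. By Behrstock's inequality \cite{Be}, a curve with large twisting about a curve of $\beta$ crosses, with bounded twisting, each curve of $\alpha$ that meets it. The same holds with $\alpha$ and $\beta$ exchanged.

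Apply the ten multitwists in turn. We find that each curve of $(T_\alpha^rT_\beta^r)^5(\D^+)$ has twisting at least $r-C$ about some curve of $\alpha$, with $C$ independent of $r$. For large $r$, the bounded geodesic image theorem forces any geodesic from $\D^-$ to this set to pass within distance $1$ of $\alpha$. So $d(P)\geq d$. A manifold with a splitting of distance at least $3$ is hyperbolic \cite{He2,MT}.
\end{proof}

\section{Appendix: A fixed point lemma for surface groups}

Here we prove Lemma \ref{lem:list}. We prove it more generally for every compact connected orientable surface $Y$ with $\chi(Y)<0$, under the additional hypothesis that the curves of $\bdd Y$ are elliptic. For a pair of pants the empty list will do. For the other surfaces we use the following step.

\medskip
{\bf Claim}\quad If $Y$ is not a pair of pants, it contains essential nonperipheral curves $a$ and $b$ with this property. If the group of each component of $Y-a$ and of $Y-b$ is elliptic, then so is $\pi_1Y$.

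\medskip
Suppose first that $Y$ has positive genus. Take $a$ and $b$ meeting once. Then $\pi_1Y$ is generated by $a$, $b$ and the subgroup $C$ carried by the complement of a neighborhood of $a\cup b$, with $aba^{-1}b^{-1}\in C$. The group of $Y-a$ contains $C$, $a$ and $bab^{-1}$. The group of $Y-b$ contains $C$ and $b$.

So $\Fix(C)$ meets both $\Fix(a)$ and $\Fix(b)$. Moreover there is a vertex $p$ with both $p$ and $b^{-1}p$ in $\Fix(a)$. As $b$ is elliptic, it fixes the midpoint of the segment joining them. So $\Fix(a)$ meets $\Fix(b)$. The three subtrees therefore have a common vertex.

Suppose next that $Y$ is planar. Take standard boundary generators, call three consecutive ones $x,y,z$, and let $C$ be generated by the rest. Then $xyz\in C$, so $C$ and any two of $x,y,z$ generate $\pi_1Y$. Take $a=xy$ and $b=yz$. By hypothesis $\langle x,y\rangle$, $\langle z,C\rangle$, $\langle y,z\rangle$ and $\langle x,C\rangle$ are elliptic.

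If $\Fix(x)$ meets $\Fix(z)$, then $x$, $z$ and $C$ have a common fixed vertex. If not, the shortest segment from $\Fix(x)$ to $\Fix(z)$ lies in both $\Fix(y)$ and $\Fix(C)$. Its initial vertex is fixed by $x$, $y$ and $C$. This proves the claim.

\medskip
Now induct on the number of curves in a pants decomposition of $Y$. The list for $Y$ consists of the lists for the components of $Y-a$, then $a$, then $b$, and then the lists for the components of $Y-b$. Fix exponents, and an action in which $\bdd Y$ and all the curves $\gamma_i$ are elliptic. Let $f$ be the product of the twists up to and including the one about $a$. It preserves $a$ and each component of $Y-a$.

The curve $a$ is one of the $\gamma_i$. The $\gamma_i$ that precede it are exactly those required by the inductive hypothesis for the components of $Y-a$. So the groups of these components are elliptic.

The next of the $\gamma_i$ is $f(b)$. Since $T_b$ fixes every curve in $Y-b$, the remaining $\gamma_i$ are the images under $f$ of those required for the components of $Y-b$. So the groups of the components of $Y-f(b)$ are elliptic. The claim, applied to $f(a)=a$ and $f(b)$, shows that $\pi_1Y$ is elliptic. \qed

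\end{document}
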